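\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\Elm}{Elm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
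\DeclareMathOperator{\Car}{Car}

\begin{document}

\title[Isomorphisms between moduli spaces of connections]{Isomorphisms between moduli spaces of meromorphic connections over the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14D20; Secondary 34M55, 34M56, 14E07, 14G17}
\keywords{Irregular connection, Fourier transform, middle convolution, Okamoto symmetry, Torelli theorem, $p$-curvature}

\begin{abstract}
We classify the algebraic isomorphisms between moduli spaces of meromorphic connections on $\pp^1_\cc$ with fixed formal type and generic exponents. The rank and the poles are arbitrary, and the singularities may be irregular and ramified. In dimension greater than $2$, we prove that every isomorphism is a composition of M\"obius transformations, rank one twists, Fourier transforms and duality. This is an analogue, for non-rigid connections, of the theorem of Katz, Deligne and Arinkin.
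\end{abstract}

\maketitle

\section{Introduction}

In this paper, we find all isomorphisms between moduli spaces of meromorphic connections over the Riemann sphere, when the exponents are generic and the dimension is greater than $2$. By a connection on $X:=\pp^1_\cc$ we mean a finite dimensional $\cc(x)$-vector space $V$ with a connection. Its \emph{formal type} $\tau$ is the collection of the isomorphism classes of its completions at the points of $X$. A semisimple formal type consists of a finite set $\bt$ of poles and, at each pole, of finitely many irreducible formal connections $L_j$ with multiplicities $m_j$. Each $L_j$ is given by an irregular part, possibly ramified, and by an exponent $\nu_j\in\cc$. We call $\tau$ \emph{generic} when the Fuchs relation is the only resonance between the exponents (see Definition \ref{def:generic}). Nothing is required of the position of the poles or of the irregular parts.

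Connections of generic type $\tau$ form a smooth quasi-projective variety $M(\tau)$ of even dimension. Among these varieties are the phase spaces of the Painlev\'e, Garnier, Schlesinger and Jimbo--Miwa--Ueno equations. For logarithmic connections of rank $2$ with $n$ poles, we get the spaces $M(\bt,\bnu)$ of Loray and Saito \cite{LS}. They prove that two Lagrangian fibrations identify $M(\bt,\bnu)$ birationally with $\pp^{n-3}\times\pp^{n-3}$. By the Riemann--Hilbert correspondence, the analytic type of $M(\bt,\bnu)$ does not depend on $\bt$ either. We ask how much of $\tau$ is remembered by the algebraic variety $M(\tau)$.

\subsection{Standard transformations}

Four operations on irreducible connections induce isomorphisms between moduli spaces:
\begin{itemize}
\item pull-back by a M\"obius transformation of $X$;
\item twist by a connection of rank one;
\item Fourier transform;
\item duality.
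\end{itemize}
We call a finite composition of them a \emph{standard transformation}. The Fourier transform changes the rank, the number of poles and their order. Katz's middle convolution is standard, and so is the Okamoto symmetry of Painlev\'e VI, which exchanges the two fibrations of \cite{LS} when $n=4$. Elementary (or Schlesinger) transformations do not change $V$, so they are the identity in this language.

\subsection{Spectral fibration}

An isomorphism need not preserve either fibration of \cite{LS}, as the Okamoto symmetry shows. We use a third fibration, which exists only after reduction modulo a prime $p$. It is the map
$$h:M(\tau)_p\longrightarrow B_p\simeq\mathbb A^g,\qquad 2g=\dim M(\tau),$$
which sends a connection to the spectral curve of its $p$-curvature. Its general fiber is a torsor under the Jacobian of that curve. Since $h$ is proper and $B_p$ is affine, every isomorphism preserves this fibration. The main work is to bring this information back to characteristic $0$.

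\subsection{Results}

\begin{theorem}\label{thm:main}
Let $\tau$ and $\tau'$ be generic formal types on $\pp^1_\cc$ with $\dim M(\tau)>2$, and let
$$\phi:M(\tau)\stackrel{\sim}{\longrightarrow}M(\tau')$$
be an isomorphism of algebraic varieties. Then there is a standard transformation $\Phi$ such that $\phi(V)\simeq\Phi(V)$ for every $V\in M(\tau)$.
\end{theorem}

We do not assume that $\phi$ respects the symplectic structures, or that it extends along isomonodromic deformations.

\begin{corollary}\label{cor:torelli}
For generic types with $\dim M(\tau)>2$, the varieties $M(\tau)$ and $M(\tau')$ are isomorphic if, and only if, $\tau$ and $\tau'$ are related by a standard transformation.
\end{corollary}

For a logarithmic type of rank $r$, let $m_a^{\max}$ be the largest multiplicity of an exponent at the pole $a$. The following inequality says that every middle convolution increases the rank:
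\begin{equation}\label{eq:strict}
\sum_{a\in\bt}(r-m_a^{\max})>2r.
\end{equation}

\begin{theorem}\label{thm:log}
In Theorem \ref{thm:main}, assume that $\tau$ and $\tau'$ are logarithmic and satisfy \eqref{eq:strict}. Then $\phi$ is the composition of a M\"obius transformation, a twist and possibly the duality.
\end{theorem}

For such types, the variety thus determines the rank, the configuration of the poles, and the exponents modulo $\zz$ up to twist and a global sign. For $M(\bt,\bnu)$, condition \eqref{eq:strict} reads $n\ge5$.

Let us compare with earlier work. In dimension $0$, the moduli space is a single rigid connection. There, the conclusion of Theorem \ref{thm:main} is the theorem of Katz \cite{Katz}, Deligne and Arinkin \cite{ArinkinRigid}, and it needs no genericity. In dimension $2$, the symmetries were studied by Okamoto \cite{Okamoto} and Sakai \cite{Sakai}, and Arinkin and Lysenko \cite{AL} found all isomorphisms between the Painlev\'e VI spaces. In higher dimension, Boalch \cite{Boalch}, Rains \cite{Rains} and Dou\c cot \cite{Doucot} construct and organize many equivalences. The classification problem is discussed in \cite[Section 1]{Doucot}, where equivalence under the first three operations and admissible deformations is taken as a working definition. Theorem \ref{thm:main} shows that, for generic de Rham spaces, the first three operations and duality leave no isomorphism out. For curves of genus at least $3$, Torelli theorems for connections are due to Biswas and Mu\~noz \cite{BM}, by Hodge theory. We do not treat non-generic types, nor dimension $2$.

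The proof has three parts. In Section \ref{sec:cremona}, we show that $\phi$ induces a birational map of the plane which preserves the area form up to sign and matches the spectral curves. In Section \ref{sec:untwist}, we reduce this map to the identity by standard transformations. In Section \ref{sec:main}, we show that what remains of $\phi$ is a twist.

Several ideas come from elsewhere. Working modulo an infinitely large prime follows Tsuchimoto \cite{Tsuchimoto} and Belov-Kanel and Kontsevich \cite{BK}. The description of $h$ adapts \cite{BB,Groechenig}; related orders on surfaces appear in \cite{Rains}. Lemma \ref{lem:cartier} follows an idea of Bitoun \cite{Bitoun}. Recovering a surface from the kernel of a $2$-form is due to Hurtubise \cite{Hurtubise}. Lemma \ref{lem:descent} transposes to plane curves the inequalities of \cite[Section 4]{ArinkinRigid}.

\section{Moduli space of connections}

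\subsection{Definition of the moduli space}

At $a\in X$ we use the coordinate $z=x-a$, or $z=1/x$. An irreducible formal connection at $a$, of rank $e$, has the form
$$L=\bigl(\cc((u)),\,d+\theta\bigr),\qquad z=u^e,\qquad \theta=\Bigl(\nu+\sum_{i>0}c_iu^{-i}\Bigr)\frac{du}{u},$$
where the irregular part $\theta-\nu\,du/u$ has $e$ distinct Galois conjugates. The form $\theta$ is unique up to conjugation and up to adding an integer to $\nu$.

A semisimple type $\tau$ of rank $r$ is given by a finite set $\bt\neq\emptyset$ and by a finite set $J=\bigsqcup_{a\in\bt}J_a$ of \emph{components} $L_j$. They have data $(e_j,\theta_j,\nu_j)$ and multiplicities $m_j\ge1$, and those at the same point are pairwise non isomorphic. We have
$$\sum_{j\in J_a}e_jm_j=r,\qquad d:=-\sum_{j\in J}m_j\Bigl(\nu_j+\frac{e_j-1}{2}\Bigr)\in\zz,$$
the second condition being the Fuchs relation. Outside $\bt$ the only component is the trivial one, so we may enlarge $\bt$ freely. Put
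$$\Lambda:=\Bigl\{n\in\zz^J\ ;\ \sum_{j\in J_a}e_jn_j\text{ does not depend on }a\Bigr\}.$$

\begin{definition}\label{def:generic}
Let $\ff\subset\cc$ be a subfield. A semisimple type is \emph{generic over $\ff$} if the only $n\in\Lambda$ with $\sum_jn_j\nu_j\in\ff$ are the integer multiples of $m=(m_j)$. In the Introduction, generic means generic over $\overline\qq$.
\end{definition}

Genericity implies that $\gcd(m_j)=1$ and that all connections of type $\tau$ are irreducible. When $\gcd(m_j)=1$, genericity over $\overline\qq$ holds outside countably many hyperplanes in the space of exponents.

A connection of type $\tau$ extends uniquely to a bundle $E$ on $X$, of degree $d$, which is non singular outside $\bt$ and whose completion at each $a\in\bt$ is
\begin{equation}\label{eq:local}
\widehat E_a=\bigoplus_{j\in J_a}E_j,\qquad E_j\simeq\bigl(\cc[[u]]^{m_j},\ d+\theta_j+R_j(u)\,du\bigr),
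\end{equation}
with $R_j$ a matrix of power series. The term $R_j$ can be removed in characteristic $0$, but we need it in characteristic $p$. For generic $\tau$, the moduli space $M(\tau)$ of these bundles is a smooth quasi-projective scheme (see \cite{BE} and \cite[Section 12]{Rains}). We always assume that it is not empty.

Scalars act on $\det(E_j/uE_j)$ with weight $m_j$. Fix integers $l_j$ with $\sum l_jm_j=1$. There is then a universal family $\mathcal E$, which we normalize by requiring that $\bigotimes\cL_j^{l_j}$ be trivial, where
$$\cL_j:=\det(\mathcal E_j/u\mathcal E_j).$$
We also put $\Theta:=\det R\Gamma(X,\mathcal E)^{-1}$.

\subsection{Isomorphisms between moduli spaces: elementary and Fourier transformations}

For $n\in\zz^J$, the elementary transformation $\Elm^n$ replaces $E_j$ by $u^{n_j}E_j$. It changes $\nu_j$ into $\nu_j+n_j$ and $d$ into $d-\sum n_jm_j$. We have
\begin{equation}\label{eq:elm}
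(\Elm^n)^*\cL_j\simeq\cL_j,\qquad(\Elm^n)^*\Theta\simeq\Theta\otimes\bigotimes_j\cL_j^{n_j}.
\end{equation}

Let $V$ be irreducible of rank at least $2$, and let $N\subset V$ be its minimal extension to the affine line. The Fourier transform $\widehat V$ is $\cc(\partial)\otimes_{\cc[\partial]}N$, where $\hat x$ acts by $\partial$ and $\hat\partial$ acts by $-x$. We use two known facts.
\begin{enumerate}
\item[(F1)] The type of $\widehat V$ depends only on the type of $V$. The map $V\mapsto\widehat V$ is an isomorphism between the corresponding moduli spaces of irreducible connections (\cite[Section 5]{ArinkinRigid}; see also \cite[Corollary 5.8]{ArinkinFourier} and \cite{Rains}).
\item[(F2)] Assume that the type of $V$ is semisimple and has no component $d+c\,dx$ at infinity. Then the same holds for $\widehat V$. If we disregard the trivial components at finite points, the components of $V$ and of $\widehat V$ correspond bijectively, with the same multiplicities and the same exponents modulo $\frac12\zz$. This is the stationary phase formula \cite{BE,Sabbah}.
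\end{enumerate}
The middle convolution with parameter $\lambda$ is the Fourier transform, followed by the twist by $d+\lambda\,d\hat x/\hat x$ and by the inverse Fourier transform.

\begin{lemma}\label{lem:generic}
Let $\tau$ be generic over $\ff$, with $\dim M(\tau)>0$. M\"obius transformations, twists and duality preserve genericity. Assume that the trivial connection is a component of $\tau$ at every finite point. Then the Fourier transform of $\tau$ is generic. If moreover $d+\lambda\,dx/x$ is a component at infinity, the middle convolution with parameter $\lambda$ is generic.
\end{lemma}

\begin{proof}
The first claim is clear. In the rest of this proof we allow zero multiplicities. Definition \ref{def:generic} still makes sense, and erasing a component of multiplicity zero preserves genericity.

Take $\infty\in\bt$, and let $J^*$ be the set of components other than the trivial ones at finite points. The projection $\Lambda\to\zz^{J^*}$ is bijective. So genericity says that $\sum_{J^*}n_j\nu_j\in\ff$ only when $n$ is a multiple of $m|_{J^*}$. As $r\ge2$, this excludes a component $d+c\,dx$ at infinity. By (F2), the transformed type is generic, even after adding the trivial component at all finite points.

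If $d+\lambda\,dx/x$ is a component at infinity, then $d-\lambda\,d\hat x/\hat x$ is a component of the transformed type at $0$. It becomes trivial after the twist, so the same argument applies again.
\end{proof}

\subsection{Reduction modulo $p$}

Fix a non principal ultrafilter on the set of primes. ``For almost all $p$'' refers to this ultrafilter. The ultraproduct of the fields $k=\overline{\ff}_p$ is algebraically closed, of characteristic $0$, and has the cardinality of the continuum. We identify it with $\cc$. A complex variety, morphism or bundle $Y$ then has a reduction $Y_p$ over $k$ for almost all $p$, with the same constructible properties. Conversely, a sequence of points, or of maps of bounded degree, is the reduction of a complex one.

The Frobenius maps define an automorphism $\sigma$ of $\cc$. From now on, $\ff$ is its fixed field, that is, the ultraproduct of the $\ff_p$. The extension $\cc/\ff$ has infinite transcendence degree: take $t_1,t_2,\ldots$ with $t_{i,p}$ of degree at least $p$ over $\ff_p(t_{1,p},\ldots,t_{i-1,p})$. Let $k_0$ be the field generated by the exponents of the two types in Theorem \ref{thm:main}. We choose the identification so that a transcendence basis of $k_0$ is algebraically independent over $\ff$. Then $k_0\cap\ff\subset\overline\qq$, and both types are generic over $\ff$. \emph{In the sequel, generic means generic over $\ff$}, and statements about reductions are meant for almost all $p$.

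\begin{lemma}\label{lem:jets}
For generic $\tau$, the reduction $M(\tau)_p$ is the moduli space of irreducible connections of degree $d$ over $k$ which are non singular outside $\bt$ and satisfy \eqref{eq:local}. The decomposition \eqref{eq:local} and the action of $u$ are unique.
\end{lemma}

\begin{proof}
Irreducible connections with bounded poles and fixed degree form a bounded family. So it is enough to see that \eqref{eq:local} is a condition on a jet whose order is independent of $p$.

Let $\nabla^0$ be the model with all $R_j=0$. Its algebra of $k((z))$-linear endomorphisms is $\mathfrak l\oplus\mathfrak m$, where $\mathfrak l=\bigoplus_j\mathrm M_{m_j}(k((u)))$ and $\mathfrak m$ is the orthogonal of $\mathfrak l$ for the trace. After ramification, $\mathfrak m$ is a sum of connections $d+\theta-\theta'$, where $\theta\neq\theta'$ are conjugates of the forms $\theta_j$. Each difference has either a multiple pole or, by genericity, a residue outside $\ff_p$. Hence $\nabla^0:\mathfrak m\to\mathfrak m\,dz$ is bijective, and its inverse lowers the vanishing order by a bounded amount.

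It follows that, for $N$ large and independent of $p$, successive gauge transformations remove the $\mathfrak m$-part of any perturbation $\nabla^0+O(z^N)$. This gives \eqref{eq:local}. Conversely, for large $p$, each $R_j$ can be made $O(z^N)$. So \eqref{eq:local} says that the $N$-jet of the connection lies in the orbit of that of $\nabla^0$, and the argument works in families. The terms $R_j$ do not affect injectivity on $\mathfrak m$, which gives uniqueness.
\end{proof}

\section{The spectral fibration}

In this section $\tau$ is generic.

\subsection{The spectral surface}

The center of $k[x]\langle\partial\rangle$ is $k[\xi,\eta]$, with $\xi=x^p$ and $\eta=\partial^p$. The pole $x=a$ corresponds to $\xi=a^\sigma$, which we still denote by $a$. The $p$-curvature of $d+f\,dx$ is $f^p+f^{(p-1)}$. We regard it as a function of $\xi$ and multiply it by $d\xi$. This defines an additive map $\theta\mapsto\bar\theta$ on complex rational $1$-forms. On polar parts, with $w=u^p$, it is given by
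$$\theta=\Bigl(\nu+\sum_{i>0}c_iu^{-i}\Bigr)\frac{du}u\quad\longmapsto\quad\bar\theta=\Bigl(\nu^\sigma-\nu+\sum_{i>0}c_i^\sigma w^{-i}\Bigr)\frac{dw}w.$$
In particular, this map is surjective.

Let $U$ be the complement of $\bt$ in the $\xi$-line $\pp^1$, and let $\zeta$ be the local coordinate at $a$. For $j\in J_a$, the equations
\begin{equation}\label{eq:chart}
\zeta=w^{e_j},\qquad\eta\,d\xi=\bar\theta_j+v\,dw
\end{equation}
define an \'etale map to $T^*U$ from a punctured neighborhood of the line $w=0$ in the $(w,v)$-plane. We use it to glue this affine line, called $F_j$, to $T^*U$. The conjugates of the forms $\bar\theta_j$, $j\in J_a$, are all distinct, so an arc has at most one limit. We obtain a smooth separated algebraic space of dimension $2$, hence a quasi-projective surface
$$S=S(\tau)=T^*U\sqcup\bigsqcup_{j\in J}F_j.$$
Such surfaces appear in \cite{Oblezin,Kontsevich,Rains}. The form $\omega:=d\xi\wedge d\eta=dw\wedge dv$ is symplectic on $S$, and the fiber over $a$ is $\sum_{j\in J_a}e_jF_j$. We fix a smooth projective compactification $\overline S$.

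A \emph{spectral curve} is a complete effective divisor $C\subset S$ with $C\cdot F_j=m_j$ for all $j$. Let $B$ be the set of spectral curves. We will see that it is not empty. The next two lemmas hold over $\cc$ and over $k$.

\begin{lemma}\label{lem:base}
The set $B$ is an affine space, and all spectral curves are integral. Let $g$ be their arithmetic genus. Then $B$ is open in a complete linear system $|C|\simeq\pp^g$ on $\overline S$. If $g\ge1$, this system has no base point and cuts out the complete canonical system on each $C\in B$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset S$ be a complete curve and put $n_j=\Gamma\cdot F_j$. Then $n\in\Lambda$. The residue theorem for $\eta\,d\xi$ gives $\sum n_j(\nu_j^\sigma-\nu_j)=0$, that is, $\sum n_j\nu_j\in\ff$. Over $\cc$ we get
\begin{equation}\label{eq:complete}
(\Gamma\cdot F_j)_j\in\zz m.
\end{equation}
So spectral curves are integral. The same holds over $k$, since only the finitely many $n$ with $0\le n\le m$ are involved.

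A spectral curve is given by a monic polynomial $P(\eta)$ of degree $r$, regular over $U$, with exactly $m_j$ roots that stay finite in the chart \eqref{eq:chart}. The leading term of the difference between $\bar\theta_j$ and any other root is determined by $\tau$. So the condition on $P$ reads
$$P=w^{b_j}\bigl(\kappa_jv^{m_j}+\text{lower terms in }v\bigr)+O(w^{b_j+1}),$$
where $b_j$ and $\kappa_j\ne0$ depend only on $\tau$. These conditions are affine.

Since $\overline S$ is rational and $B$ is connected, $B$ lies in one linear system $|C|$. It is the open set of members contained in $S$. We have $\cO_C(C)=\omega_C$ and $H^1(\overline S,\cO)=0$, whence the exact sequence
$$0\to H^0(\cO_{\overline S})\to H^0(\cO_{\overline S}(C))\to H^0(\omega_C)\to0.$$
Finally, $\omega_C$ is globally generated when $g\ge1$.
\end{proof}

Assume $g\ge2$. Let $\cC\subset S\times B$ be the universal curve, let $K$ be the function field of $B$, and let $C_K$ be the generic spectral curve. It is smooth, by Bertini's theorem over $\cc$. Consider the following property:
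\begin{equation}\label{eq:ample}
C\cdot\Gamma>0\ \text{ for every irreducible curve }\Gamma\subset S\text{ and every }C\in B.
\end{equation}
It says that the map defined by $|C|$ is quasi-finite on $S$, so it passes from $\cc$ to $k$.

\begin{lemma}\label{lem:genericcurve}
Assume $g\ge2$.
\begin{enumerate}
\item The group of $K$-points of the Picard scheme of $C_K$ is generated by the divisors $F_j|_{C_K}$.
\item We have $\End_K(\Jac C_K)=\zz$.
\item If \eqref{eq:ample} holds and $\sum n_jF_j$ is torsion on $C_K$, then $n_j/e_j$ is constant on each $J_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The curve $C_K$ has the divisor $\sum l_jF_j$ of degree one, so this group is $\Pic(C_K)$. The universal curve over $|C|$ is a projective bundle over $\overline S$. Hence $\Pic(\overline S)\to\Pic(C_K)$ is onto. This map factors through $\Pic(S)$, which is generated by the $F_j$.

(2) The fibered square of the universal curve over $|C|$ maps to $\overline S\times\overline S$. It is a projective bundle over the set of pairs separated by $|C|$. The remaining pairs in $C_K\times C_K$ form the diagonal and, if $C_K$ is hyperelliptic, the graph of the involution. Since $\Pic(\overline S\times\overline S)=\Pic(\overline S)^2$, these curves generate the group of correspondences. They act by $\pm1$.

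(3) We may assume that $\sum n_jF_j$ is the divisor of a function $f$ on $C_K$. The fibers of $\cC\to B$ are integral and $\Pic(B)=0$. So, after multiplying $f$ by an element of $K$, the equality of divisors holds on $\cC$. The generic fiber of $\cC\to S$ is an affine space, so $f$ is a function on $S$. By \eqref{eq:ample}, the image of the smooth map $\cC\to S$ meets every curve. Hence $\mathrm{div}(f)=\sum n_jF_j$ on $S$. Thus $f$ is a unit on $T^*U$, and it depends only on $\xi$.
\end{proof}

\subsection{The fibration}

\begin{proposition}\label{prop:fibration}
There is an Azumaya algebra $\cD$ of degree $p$ on $S_p$ with the following property: $M(\tau)_p$ is the moduli space of $\cD$-modules of Euler characteristic $d+r$ which are torsion free of rank $p$ on some spectral curve. The support map $h:M(\tau)_p\to B_p$ is, \'etale locally on $B_p$, the relative compactified Jacobian. In particular, $M(\tau)$ is irreducible of dimension $2g$, and
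$$H^0(M(\tau)_p,\cO)=H^0(B_p,\cO).$$
\end{proposition}

\begin{proof}
Crystalline differential operators on a curve form an Azumaya algebra over the Frobenius twist of the cotangent bundle, compatibly with \'etale maps \cite{BB}. This defines $\cD$ on $T^*U$. On the chart \eqref{eq:chart}, take the Weyl algebra generated by $u$ and $\partial_u-\theta_j/du$. The $p$-th powers of these generators are $w$ and $v$. For $w\ne0$ this algebra is the pull-back of the previous one, so the two glue.

A connection satisfying \eqref{eq:local} is the same as a $\cD$-module on $S_p$ which is finite and flat over the $\xi$-line. Here $E_j$ is the completion along $F_j$. Locally this module is a sum of $p$ copies of a sheaf, whose Fitting support is a complete divisor $C$. Since $E_j/wE_j$ has length $pm_j$, we have $C\cdot F_j=m_j$. So $C$ is a spectral curve, and its equation is the characteristic polynomial of the $p$-curvature. As $C$ is integral, the connection is irreducible. All this holds in families, and Lemma \ref{lem:jets} gives the first claim.

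The Brauer group of a proper curve over an algebraically closed field vanishes, and so does $H^2(C,\cO)$. Hence $\cD$ has a splitting module $E^0$ on $\cC$, \'etale locally over $B_p$. Our modules are the sheaves $E^0\otimes\mathcal F$ with $\mathcal F$ torsion free of rank one, and
$$\chi(E^0\otimes\mathcal F)=\chi(E^0)+p\deg\mathcal F.$$
The residue theorem for the trace connection gives $\chi(E^0)\equiv d+r\pmod p$. So exactly one value of $\deg\mathcal F$ occurs. The compactified Jacobian of a family of integral planar curves is proper and flat, with integral fibers of dimension $g$ \cite{AIK}. The last claims follow.
\end{proof}

Let $C$ be a smooth spectral curve. On $h^{-1}(C)$, the universal family is $E^0\otimes\cP$ for a Poincar\'e bundle $\cP$. Since $u^p=w$, the cycle of $E_j^0/uE_j^0$ is $F_j|_C$. So $\cL_j$ is the norm of $\cP$ along $F_j|_C$. By our normalization, the restriction of $\cP$ to a point of $C$ is algebraically trivial. Moreover, $E^0$ is an iterated extension of $p$ line bundles on $C$. We deduce:
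\begin{enumerate}
\item[(P1)] On $h^{-1}(C)$, the class of $\Theta$ is $p$ times the principal polarization.
\item[(P2)] If $\sum n_jm_j=0$, then $\bigotimes\cL_j^{n_j}$ corresponds, up to sign, to $\sum n_jF_j|_C$ under the autoduality of $\Jac C$.
\item[(P3)] Tensoring by $\cO_C(-\sum n_jF_j)$ is the elementary transformation $\Elm^{pn}$.
\end{enumerate}

\subsection{The action of standard transformations}

From now on, all types are generic with $g\ge2$. Objects attached to $\tau'$ carry a prime.

\begin{definition}
Let $\psi$ be a complex birational map of the $(\xi,\eta)$-plane. An isomorphism $\phi:M(\tau)\to M(\tau')$ \emph{lies over} $\psi$ if, for almost all $p$ and general $V\in M(\tau)_p$, the map $\psi_p$ sends the curve $h(V)$ birationally onto $h'(\phi_pV)$.
\end{definition}

In this case $\psi$ also matches the general members of $B$ and $B'$ over $\cc$.

\begin{lemma}\label{lem:action}
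A M\"obius transformation lies over the cotangent lift of its $\sigma$-conjugate. The twist by $d+\theta$ lies over the translation by $\bar\theta$. Duality lies over $(\xi,\eta)\mapsto(\xi,-\eta)$. A Fourier transform between generic types lies over $(\xi,\eta)\mapsto(\eta,-\xi)$.
\end{lemma}

\begin{proof}
Only the last claim needs a proof. It suffices to check it on the reductions of each complex point $V$, since a sequence of counterexamples would define such a point. Take a nonzero element of the minimal extension of $V$, and an operator $Q\in\cc[x]\langle\partial\rangle$ of order $r$ which kills it. The cyclic module defined by $Q$ localizes to $V$, and it maps onto $\widehat V$ after tensoring with $\cc(\partial)$. Both facts persist modulo $p$. So the support of this module over $k[\xi,\eta]$ lies in the union of $h(V_p)$ and of lines $\xi=\mathrm{const}$, and it contains the spectral curve of $\widehat V_p$. The latter is integral, of degree at least $2$ over the $\eta$-line. Hence it is $h(V_p)$.
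\end{proof}

In particular, the middle convolution of Lemma \ref{lem:generic} lies over
\begin{equation}\label{eq:mc}
(\xi,\eta)\mapsto(\xi-\bar\lambda/\eta,\ \eta),\qquad\bar\lambda:=\lambda^\sigma-\lambda\ne0.
\end{equation}

\section{From isomorphisms to birational maps of the plane}\label{sec:cremona}

\begin{theorem}\label{thm:cremona}
Every isomorphism $\phi:M(\tau)\to M(\tau')$ lies over a birational map $\psi$ such that $\psi^*\omega=\pm\omega$.
\end{theorem}

We will recover $\omega$ from a Brauer class. For a field $F$ of characteristic $p$, there is a natural additive map $\Omega^1_F\to\Br(F)$, written $\alpha\mapsto[\alpha]$. Its kernel consists of the forms $\vartheta-\Car(\vartheta)$, where $\vartheta$ is closed and $\Car$ is the Cartier operator \cite[Section 9.2]{GS}. The generic fiber of $\cD$ is the cyclic algebra with $x^p=\xi$ and $(x\partial)^p-x\partial=\xi\eta$. With the appropriate sign convention, its class is $[\eta\,d\xi]$.

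\begin{lemma}\label{lem:cartier}
Let $\alpha$ be a rational $1$-form on a complex variety $Y$. If $[\alpha_p]=0$ for almost all $p$, then $d\alpha=0$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is smooth and projective, and that the poles of $\alpha$ lie in a simple normal crossing divisor $Z$. Write $\alpha_p=\vartheta-\Car\vartheta$ with $\vartheta$ closed. Fix a component $t=0$ of $Z_p$, and let $n(\vartheta)$ be the least $n\ge0$ such that $t^n\vartheta$ is logarithmic along it.

In the $t$-adic expansion of a closed form, the terms of degree prime to $p$ are exact, and $\Car$ divides the other degrees by $p$. So $n(\Car\vartheta)\le n(\vartheta)/p$. It follows that $n(\vartheta)=n(\alpha_p)$, which is less than $p$, and then that $n(\Car\vartheta)=0$. Thus $d\alpha_p=-d\Car\vartheta$ is logarithmic along $Z_p$. Hence $d\alpha$ is a global logarithmic form on $Y$ which is exact on $Y\setminus Z$. By \cite{Deligne}, it is zero.
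\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cremona}]
Write $M=M(\tau)$. By Proposition \ref{prop:fibration}, there is an isomorphism $\beta_p:B_p\to B'_p$ with $h'\circ\phi_p=\beta_p\circ h$.

{\bf Step 1: the degree of $\beta_p$ is bounded.}
Embed $M$ in a projective space by a line bundle $H$ such that $H\otimes\Theta^{-1}$ is ample. By (P1), each smooth fiber of $h$ has degree at least $g!\,p^g$.

On a dense open subset of $M$, the universal connection has a matrix $A/q$, where $A$ and $q$ are polynomials in $x$ whose coefficients are forms of fixed degree. The $n$-th iterate has matrix $A_n/q^n$, with
$$A_{n+1}=q\,\partial_xA_n-n(\partial_xq)A_n+AA_n.$$
So the coordinates of $h$ are quotients of forms of degree at most $cp$, with a common denominator and with $c$ independent of $p$. The same holds for $h'\circ\phi_p$.

Let $f$ be a coordinate of $\beta_p$. As $df\neq0$, a general level set of $f$ meets a general line of $B_p$ in $\deg f$ distinct points. In a dense open subset of $M_p$, the fibers over these points are the components of a set defined by $g$ equations of degree at most $cp$. B\'ezout's inequality gives
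$$\deg f\cdot g!\,p^g\le\deg M\cdot(cp)^g.$$
So $\deg f$ is bounded, and the $\beta_p$ are the reductions of a complex isomorphism $\beta$. We use it to identify $B$ and $B'$.

{\bf Step 2: the spectral curves are isomorphic.}
Put $K=k(B_p)$. The generic fibers of $h$ and $h'$ are torsors under $\Jac C_K$ and $\Jac C'_K$. So $\phi_p$ is equivariant for a unique isomorphism of these Jacobians. By Lemma \ref{lem:genericcurve}(2), it respects the principal polarizations. By the Torelli theorem over $K$ \cite{Serre}, it equals $\epsilon\,\gamma_{p*}$, for an isomorphism $\gamma_p:C_K\to C'_K$ and a sign $\epsilon$. The sign is the same for almost all $p$.

Over a dense open subset of $B$, the isomorphisms between the two complex families of curves form a finite \'etale cover. Its irreducible components stay irreducible modulo $p$. Hence the $\gamma_p$ are the reductions of a birational map $\gamma:\cC\dashrightarrow\cC'$ over $B$.

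{\bf Step 3: $\gamma^*\omega=\epsilon\,\omega$ on $\cC$.}
Consider the exact sequence
$$\Br(K)\to\Br(C_K)\to H^1\bigl(K,\Pic(C_{K^{\rm sep}})\bigr).$$
The image of $[\cD]$ is the torsor of splitting modules, which is induced from the generic fiber of $h$. So $\gamma_p^*[\cD']-\epsilon[\cD]$ comes from a class $b\in\Br(K)$.

Evaluation and corestriction define a pairing $\Br(C_K)\times\Pic(C_K)\to\Br(K)$ (see \cite{CTS}). By Tsen's theorem, $[\cD]$ vanishes at the generic point of each $F_j$. By Lemma \ref{lem:genericcurve}(1), it is therefore orthogonal to $\Pic(C_K)$. The same holds for $[\cD']$. Pairing with a divisor of degree one gives $b=0$. We can now apply Lemma \ref{lem:cartier} to $\gamma^*(\eta\,d\xi)-\epsilon\,\eta\,d\xi$.

{\bf Step 4: descent to the surfaces.}
We are now over $\cc$. At a general point of $\cC$, the kernel of $\omega$ is the tangent space to the fiber of $\cC\to S$. These fibers are irreducible. By Step 3, $\gamma$ sends them to the fibers of $\cC'\to S'$. So it descends to the required map $\psi$.
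\end{proof}

\section{Simplifying the birational map}\label{sec:untwist}

This section takes place in characteristic $0$.

\subsection{Discs}

For a Puiseux form $\mu=f(\zeta)\,d\zeta$ at $a$, let $\rho(\mu):=-\ord_\zeta f$ be its pole order. A \emph{ball} of radius $\rho_0$ is a set $\{\mu\ ;\ \rho(\mu-\mu_0)\le\rho_0\}$. For two balls or points, we call
$$\rho(D,D'):=\max\{\rho(\mu-\mu')\ ;\ \mu\in D,\ \mu'\in D'\}$$
their distance. It satisfies the ultrametric inequality, and $\rho(D,D)$ is the radius of $D$.

The \emph{discs} of $\tau$ at $a$ are the balls of radius $1-1/e_j=\rho(dw)$ centered at the conjugates of the $\bar\theta_j$, $j\in J_a$. A disc is \emph{ramified} if $e_j>1$. The trivial component gives the disc $\{\rho\le0\}$. Distinct discs are at distance at least $1$, and distinct conjugate discs are at distance at least $1+1/e_j$.

Let $\Gamma$ be an irreducible curve on which $\xi$ has degree $s>0$. Over $a$ it has $s$ Puiseux branches $\eta\,d\xi=\mu_i$. A branch has its center in $S$ if, and only if, it lies in a disc. For a ball $D$ at $a$, put
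$$\delta_a(D,\Gamma):=\sum_{i=1}^s\rho(D,\mu_i).$$
Let $D_1,\ldots,D_r$ be the discs at $a$, each repeated $m_j$ times. For $C\in B$, we have
\begin{equation}\label{eq:inter}
C\cdot\Gamma=\sum_a\sum_{i=1}^s\sum_{l=1}^r\rho(D_l,\mu_i)-2rs.
\end{equation}
Indeed, take $C\ne\Gamma$, with branches $\mu'_l\in D_l$. The resultant $\prod(\mu_i-\mu'_l)$ is a rational $rs$-differential on $\pp^1$, so its pole orders add up to $2rs$. If $\mu_i\notin D_l$, then $\rho(\mu_i-\mu_l')=\rho(D_l,\mu_i)$. If $\mu_i\in D_l$, it is smaller by $\ord_\zeta(v_i-v'_l)$, in the notation of \eqref{eq:chart}. These corrections add up to $C\cdot\Gamma$.

\subsection{Lowering the degree of a curve}

\begin{lemma}\label{lem:descent}
For each $a$, let $D_a$ be a disc of $\tau$ or a ball of radius $1$. Assume that
$$\sum_a\delta_a(D_a,\Gamma)<2s.$$
Then there is a standard transformation from $\tau$ to a generic type, lying over a map $(\xi_1,\eta_1)$ which preserves $\omega$, such that $\xi_1$ has degree less than $s$ on $\Gamma$ (if it is defined on $\Gamma$). The transformation depends only on the $D_a$. It depends on a ball of radius $1$ only through the ball of radius $2$ containing it.
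\end{lemma}

\begin{proof}
Write $\delta_a=\delta_a(D_a,\Gamma)\ge0$. Call $a$ \emph{bad} if $D_a$ is not an unramified disc.

Suppose that $D_a$ is a ramified disc of index $e$, and fix a Galois automorphism which moves it. If a branch is at distance less than $1$ from $D_a$, its image under this automorphism is at distance at least $1+1/e$. We pair these two branches. Their distances to $D_a$ add up to at least $(1-1/e)+(1+1/e)=2$. All unpaired branches are at distance at least $1$. So $\delta_a\ge s$, and this also holds for a ball of radius $1$. Hence there is at most one bad point, and we move it to infinity.

After a twist, the trivial connection is a component at every finite point $a$, and $D_a=\{\rho\le0\}$ there. We are still free to twist by polynomial forms.

{\bf Case 1: no point is bad.}
We arrange that $D_\infty$ comes from a component $d+\lambda\,dx/x$, and we apply the middle convolution. The new type is generic by Lemma \ref{lem:generic}. By \eqref{eq:mc}, the level curve $\xi_1=c$ is the graph of $\mu_c=\bar\lambda\,d\xi/(\xi-c)$. This form lies in $D_a$ for all $a\ne c$. For general $c$, the $s$-differential $\prod(\mu_i-\mu_c)$ therefore has at most $\sum\delta_a+s$ poles. So it has at most $\sum\delta_a-s<s$ zeros, which bounds the degree of $\xi_1$ on $\Gamma$.

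{\bf Case 2: infinity is bad.}
We remove from a center $\mu_0$ of $D_\infty$ all terms of integral pole order greater than $2$. Then $\rho_0:=\rho(D_\infty,0)$ is at most $2$, or has a denominator $q\ge2$. We claim that, at infinity,
\begin{equation}\label{eq:claim}
\sum_i\max\bigl(2,\rho(\mu_i)\bigr)\le\sum_i\bigl(\rho(D_\infty,\mu_i)+1\bigr)=\delta_\infty+s.
\end{equation}

Assume $\rho_0\le2$. For an unpaired branch, the inequality holds term by term. A pair contributes $4$ on the left and at least $4$ on the right.

Assume $\rho_0>2$. A branch with $\rho(\mu)\ne\rho_0$ is at distance $\max(\rho_0,\rho(\mu))$ from $D_\infty$, so the inequality holds for it. Among the branches with $\rho(\mu)=\rho_0$, at most a fraction $1/q$ have the same leading coefficient as $\mu_0$, by Galois symmetry. Their distance to $D_\infty$ is at least its radius, hence at least $1-1/q$. The others are at distance $\rho_0$. So the mean distance of the branches with $\rho(\mu)=\rho_0$ is at least
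$$\rho_1:=(1-1/q)(\rho_0+1/q).$$
If $\rho_0>3$, then $\rho_1\ge(1-1/q)(3+2/q)\ge2$, so that $\delta_\infty\ge2s$, which is excluded. Hence $\rho_0+1/q\le3$ and $\rho_1\ge\rho_0-2/q\ge\rho_0-1$. This proves \eqref{eq:claim}.

We now apply the Fourier transform, which gives a generic type by Lemma \ref{lem:generic}. The number of poles of $\xi_1=\eta$ on $\Gamma$ is
\[
\sum_{a\ne\infty}\delta_a+\sum_i\max\bigl(0,\rho(\mu_i)-2\bigr)\le\sum_a\delta_a-s<s.\qedhere
\]
\end{proof}

\subsection{Reduced types}

Let $\Delta_a$ be the minimum of $\sum_{l=1}^r\rho(D_l,D)$ over the discs $D$ at $a$, and put $\Delta:=\sum_a\Delta_a$. We call $\tau$ \emph{reduced} if $\Delta\ge2r$.

\begin{proposition}\label{prop:reduced}
Every generic type is related to a reduced generic type by a standard transformation. A reduced type satisfies \eqref{eq:ample}.
\end{proposition}

\begin{proof}
If $\Delta<2r$, Lemma \ref{lem:descent} applies to the spectral curves. It gives a generic type of smaller rank, and we repeat.

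Now let $\tau$ be reduced. Curves contained in a fiber of $\xi$ meet $C$. For any other curve $\Gamma$, let $\mu$ be a branch over $a$ and let $D$ be a disc nearest to $\mu$. The ultrametric inequality gives $\rho(D_l,D)\le\rho(D_l,\mu)$ for all $l$. This is strict for $D_l=D$ when $\mu\notin D$. Hence
\begin{equation}\label{eq:lower}
\sum_l\rho(D_l,\mu)\ge\Delta_a,
\end{equation}
with strict inequality if $\mu$ lies in no disc. If $\Gamma$ is not complete, \eqref{eq:inter} gives $C\cdot\Gamma>s(\Delta-2r)\ge0$. If it is complete, \eqref{eq:complete} and \eqref{eq:inter} show that $C\cdot\Gamma$ is a positive multiple of $C^2=2g-2$.
\end{proof}

\subsection{Making the two rulings coincide}

\begin{lemma}\label{lem:divisor}
Let $\phi$ lie over $\psi$. If a prime divisor $W\subset S'$ satisfies $C'\cdot W>0$, then $\psi^{-1}$ maps it birationally onto a prime divisor of $S$.
\end{lemma}

\begin{proof}
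A general $C'\in B'$ avoids the indeterminacy points of $\psi^{-1}:S'\dashrightarrow\overline S$. So the image of $W$ meets a general $C\in B$. It is not a point, since $|C|$ has no base point. It is not contained in $\overline S\setminus S$, since $C\subset S$.
\end{proof}

\begin{proposition}\label{prop:ruling}
Let $\tau'$ be reduced, and let $\phi:M(\tau)\to M(\tau')$ lie over a map $\psi=(\xi',\eta')$ with $\psi^*\omega=\omega$. After composition with a standard transformation on the source, $\phi$ lies over the identity.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the generic level curve $\xi'=c$, defined over an algebraic closure of $\cc(c)$. Let $s$ be the degree of $\xi$ on $\Gamma$. We argue by induction on $s$. If $s=0$, then $\xi'$ is a M\"obius function of $\xi$, and we may assume $\xi'=\xi$. Then $\eta'=\eta+f(\xi)$, and a twist removes $f$.

Assume $s>0$. By Proposition \ref{prop:reduced} and Lemma \ref{lem:divisor}, the map $\psi^{-1}:S'\dashrightarrow S$ is an open immersion outside finitely many fibers of $\xi'$. So $\Gamma$ is an affine line, smoothly embedded in $S$. Its place at infinity is the divisor $\eta'=\infty$. This place has no center on $S$, because $\omega$ has a pole along it. Suppose that it lies over $\xi=a_*$, with ramification index $e$. We call the corresponding $e$ branches \emph{special} and the others \emph{ordinary}. An ordinary branch $\mu_i$ lies in a disc $D(\mu_i)$.

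The pole orders of the discriminant $\prod_{i\ne l}(\mu_i-\mu_l)$ add up to $2s(s-1)$. For each ordinary $i$, replace $\sum_{l\ne i}\rho(\mu_i-\mu_l)$ by $\delta_a(D(\mu_i),\Gamma)$. Consider a point of $\Gamma\cap F_j$ where $w$ has order $n$, allowing $F_j$ to be any fiber of $T^*U$. The diagonal terms add $n(e_j-1)$. As $\Gamma$ is smooth, the pairs of branches in the same disc add $n-1$. The total, $ne_j-1$, is the ramification of $\xi$ at this point. By the Riemann--Hurwitz formula, these numbers add up to $2s-2-(e-1)$. We get
\begin{equation}\label{eq:count}
\sum_a\Bigl(\sum_{i\text{ ordinary}}\delta_a(D(\mu_i),\Gamma)+\sum_{i\text{ special}}\ \sum_{l\ne i}\rho(\mu_i-\mu_l)\Bigr)=2s^2-1-e.
\end{equation}

{\bf Case 1: $a_*$ does not depend on $c$.}
Write a special branch as $f(\zeta,c)\,d\zeta$. In the coordinates $(\zeta,c)$, the equality $d\xi\wedge d\eta=dc\wedge d\eta'$ reads $\partial_cf=-\partial_\zeta\eta'$. Since $\eta'$ has a simple pole on $\Gamma$, the right-hand side has pole order exactly $1+1/e$. So the terms of $f$ of higher pole order do not depend on $c$, while the term of order $1+1/e$ does.

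It follows that a special branch is at distance at least $1+1/e$ from its other conjugates and from every disc. Moreover, the ball of radius $2$ around it does not depend on $c$. For special $i$, let $D(\mu_i)$ be the ball of radius $1$ around $\mu_i$. Then \eqref{eq:count} becomes
$$\sum_a\sum_{i=1}^s\delta_a(D(\mu_i),\Gamma)=2s^2-1.$$
At each $a$, let $D_a$ be a ball $D(\mu_i)$ which minimizes $\delta_a$. Then $\sum_a\delta_a(D_a,\Gamma)<2s$.

{\bf Case 2: $a_*$ depends on $c$.}
The divisor $\eta'=\infty$ then dominates the $\xi$-line and is a pole of $\omega$. So it is the divisor $\eta=\infty$, and $\eta$ has a simple pole at the infinite place of $\Gamma$. The only disc at $a_*$ is $D_{a_*}=\{\rho\le0\}$. Each special branch is at distance $1/e$ from this disc and from all other branches. So $\delta_{a_*}(D_{a_*},\Gamma)=1$, and $a_*$ contributes $(s-e)+(s-1)$ to \eqref{eq:count}. The other points contribute $2s^2-2s$. Choosing minimizing discs at these points, we get $\sum_a\delta_a(D_a,\Gamma)\le2s-1$.

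In both cases, Lemma \ref{lem:descent} gives a transformation which does not depend on $c$ and which lowers $s$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proposition}\label{prop:identity}
If $\tau'$ is reduced and $\phi:M(\tau)\to M(\tau')$ lies over the identity, then $\phi$ is a twist.
\end{proposition}

\begin{proof}
Take the same set $\bt$ for both types. By Lemma \ref{lem:divisor}, applied to $\phi$ and to $\phi^{-1}$, the lines $F_j$ are the same for $\tau$ and $\tau'$. So are the discs and the multiplicities. Thus $S=S'$ and $B=B'$, the irregular parts agree, and $\nu'_j-\nu_j\in\ff$. We use the same integers $l_j$ for both universal families.

{\bf Step 1: $\phi_p$ is an elementary transformation.}
By Lemma \ref{lem:genericcurve}(2), $\phi_p$ acts on $\Jac C_K$ by a sign $\epsilon$. Step 3 of the proof of Theorem \ref{thm:cremona}, with $\gamma=\mathrm{id}$, shows that $\epsilon=1$.

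Choose $n\in\zz^J$ congruent to $\nu'-\nu$ modulo $p$. Over $k$, the map $\Elm^n$ takes connections of type $\tau$ to connections of type $\tau'$, of some degree. It preserves the spectral curve and commutes with tensoring by line bundles on it. So, on the generic fiber of $h$, the maps $\phi_p$ and $\Elm^n$ differ by a $K$-point of the Picard scheme of $C_K$. By Lemma \ref{lem:genericcurve}(1) and (P3), there is $n(p)\in\zz^J$ such that
$$\phi_p=\Elm^{n(p)},\qquad\sum_jn_j(p)m_j=d-d'.$$
This holds on the generic fiber, hence on all of $M(\tau)_p$. It remains to control how $n(p)$ depends on $p$.

{\bf Step 2: comparing different primes.}
Let $\overline M$ be a smooth projective compactification of $M(\tau)$. Let $N$ be the quotient of $\mathrm{NS}(\overline M)\otimes\qq$ by the span of the boundary divisors. By \eqref{eq:elm}, we have on $M(\tau)_p$
$$\phi^*\Theta'\otimes\Theta^{-1}\simeq\bigotimes_j\cL_j^{n_j(p)}.$$
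Numerical classes on $\overline M$ are detected by finitely many curves, and reduction preserves intersection numbers. So this relation holds in $N$. Its left-hand side does not depend on $p$. Hence almost all $n(p)$ lie in one coset of
$$\Lambda_0:=\Bigl\{n\in\zz^J\ ;\ \sum n_jm_j=0,\ \ \sum n_j[\cL_j]=0\text{ in }N\Bigr\}.$$

Let $n\in\Lambda_0$. A power of $\bigotimes\cL_j^{n_j}$ extends to an algebraically trivial line bundle on $\overline M$. Its reduction is torsion, since the ground field is $\overline\ff_p$. By (P2), the divisor $\sum n_jF_j$ is torsion on $C_K$. By Proposition \ref{prop:reduced} and Lemma \ref{lem:genericcurve}(3), the ratio $n_j/e_j$ is constant on each $J_a$. The vectors for which these ratios are integers form a subgroup of finite index in $\Lambda_0$. Almost all $n(p)$ lie in one coset of this subgroup. So there is a fixed $n\in\zz^J$ such that
$$n_j(p)=n_j+e_jb_a(p)\quad(j\in J_a),\qquad b_a(p)\in\zz,\qquad\sum_ab_a(p)=0.$$

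{\bf Step 3: back to characteristic $0$.}
We have shown that $\phi_p$ is $\Elm^n$ followed by tensoring with $\cO_X(-\sum b_a(p)\,a)$. This line bundle, with its natural connection, is isomorphic to $(\cO_X,d+\theta_p)$, where $\theta_p$ is the logarithmic form with residues $b_a(p)$. The $\theta_p$ are the reductions of a complex logarithmic form $\theta$. For $V\in M(\tau)$, the bundles with connection $\phi(V)$ and $\Elm^n(V)\otimes(\cO_X,d+\theta)$ have isomorphic reductions for almost all $p$. So they are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:torelli}]
We have $g\ge2$ by Proposition \ref{prop:fibration}. By Proposition \ref{prop:reduced}, we may assume that $\tau'$ is reduced. By Theorem \ref{thm:cremona}, $\phi$ lies over a map $\psi$ with $\psi^*\omega=\pm\omega$. Composing with the duality on the source if necessary, we make the sign positive. By Proposition \ref{prop:ruling}, we may then assume that $\psi$ is the identity, and Proposition \ref{prop:identity} finishes the proof. The converse implication in the corollary follows from (F1).
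\end{proof}

\section{The logarithmic case}

\subsection{Arbitrary rank}

For a logarithmic type, all discs have radius $0$ and lie in $\{\rho\le1\}$, and distinct discs are at distance $1$. Hence $\Delta_a=r-m_a^{\max}$, and \eqref{eq:strict} says that $\Delta>2r$.

\begin{proof}[Proof of Theorem \ref{thm:log}]
Both types are reduced. By symmetry we may assume $r'\le r$. After a duality, $\phi$ lies over a map $\psi$ with $\psi^*\omega=\omega$. We keep the notation of the proof of Proposition \ref{prop:ruling}, and we suppose that $s>0$.

We compute $r'=C\cdot\Gamma$ by \eqref{eq:inter}. By \eqref{eq:lower}, an ordinary branch over $a$ contributes at least $\Delta_a$. In Case 1, a special branch contributes at least $r(1+1/e)\ge\Delta_{a_*}+r/e$. In Case 2, it contributes $r/e$, and $\Delta_{a_*}=0$. There are $e$ special branches, so
$$r'\ge s(\Delta-2r)+r>r,$$
a contradiction. Hence $s=0$. A M\"obius transformation and a twist then reduce $\psi$ to the identity, and Proposition \ref{prop:identity} applies.
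\end{proof}

\subsection{Rank two}

We return to the spaces $M(\bt,\bnu)$ of \cite{LS}, with $n$ poles and exponents $\nu_i^\pm$. Genericity over $\overline\qq$ means that the differences $\nu_i^+-\nu_i^-$ are $\qq$-linearly independent modulo $\overline\qq$. We have $\Delta=n$, and duality is the twist by the inverse of the trace connection.

For $n\ge5$ and such exponents, every isomorphism $M(\bt,\bnu)\simeq M(\bt',\bnu')$ is therefore given by a M\"obius transformation, a twist and elementary transformations, up to the ordering of the two exponents at each pole. For $n=4$ we have $\Delta=2r$, and middle convolution can preserve the rank: this is the Okamoto symmetry. It thus has no counterpart for any $n\ge5$, which agrees with the observation made in \cite{LS} for $n=5$.

\end{document}
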